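# Sharp error exponents in Pansu's asymptotic theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a nilpotent group of step $s$, two asymptotic left-invariant geodesic metrics were known to differ by $O(R^{1-1/s})$ at distance $R$. We replace $1/s$ by an explicit exponent asymptotic to $2.678\ldots/\ln s$, also for word metrics. This asymptotic is optimal, including the constant, and the exponent is exactly optimal for $s\le4$ and for odd $s\le21$. We deduce a strengthening of the quantitative Pansu theorem of Le Donne, Nicolussi Golo and Tettamanti. For non-stratifiable groups, we show that the Gromov–Hausdorff rate $R^{-1/s}$ cannot be improved in general. These results disprove two conjectures of Breuillard and Le Donne.

## 1. Introduction

### Setting

Let $G$ be a simply connected nilpotent Lie group of step $s\ge2$. We identify $G$ with its Lie algebra $\mathfrak g$ by the exponential map, so the identity is $0$. The lower central series is $(\mathfrak g^j)$.

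A *geodesic metric* $d$ is a left-invariant sub-Finsler metric. It is given by a norm on a bracket-generating subspace $\Delta\subset\mathfrak g$, whose closed unit ball we denote by $B$. A *word metric* $d_S$ is given by a finite symmetric generating set $S$ of a lattice $\Gamma\subset G$.

Fix an asymptotic grading, that is, subspaces with $\mathfrak g^j=V_j\oplus\mathfrak g^{j+1}$. Let $\pi_j$ be the projection to $V_j$, and let $\pi=\pi_1$. The brackets $\pi_{i+j}[x,y]$, for $x\in V_i$ and $y\in V_j$, define a stratified group $G_\infty$ on the same set. The Pansu metric $d_\infty$ is the geodesic metric on $G_\infty$ with unit ball $\pi(B)$, or $\operatorname{conv}\pi(S)$ for a word metric.

Let $D_d(R)$ be the Gromov–Hausdorff distance between the closed $R$-balls of $d$ and $d_\infty$, with the restricted metrics. Pansu [P1] proved that $D_d(R)=o(R)$.

Call $(a,j)$ a *defect* if $j>a$ and $\pi_j[V_{p_1},[\dots,[V_{p_{m-1}},V_{p_m}]]]\neq0$ for some $p_1+\dots+p_m=a$. There are no defects exactly when the grading is a stratification.

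### Previous results

Breuillard and Le Donne [BL, Proposition 3.1] proved that two geodesic metrics satisfy $d_1/d_2\to1$ if and only if $\pi(B_1)=\pi(B_2)$. In that case
$$|d_1-d_2|=O(d_1^{1-1/s}).\tag{1}$$
For word metrics and $s\geq 3$ they obtained the exponent $2/(3s)$ in place of $1/s$. They showed that $1/2$ is optimal in step 2, and made two conjectures [BL, §§1–4].

- **(I)** In (1), $1/s$ can be replaced by $1/2$. They report having checked this for $s\le4$.
- **(II)** $D_{d_S}(R)=O(R^{1/2})$ for all word metrics on nilpotent groups.

Le Donne, Nicolussi Golo and Tettamanti [LNT, Theorem 1.1] proved that, on balls of radius $R\ge1$,
$$|d-d_\infty|=O(R^{1-\alpha_\infty/\beta}).\tag{2}$$
Here $\alpha_\infty$ is the largest $\alpha$ such that $(\mathrm{id}-\pi)\Delta\subset\mathfrak g^{\alpha+1}$ and $j-a\ge\alpha$ for all defects. The number $\beta$ is the least integer for which $V_1\oplus\dots\oplus V_\beta$ contains an ideal $\mathfrak i$ such that $\Delta\subset V_1+\mathfrak i$ and the images of the $V_j$ stratify $\mathfrak g/\mathfrak i$. For every Finsler metric, $\alpha_\infty/\beta=1/s$.

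To our knowledge, (1) and (2) are the best general estimates for geodesic metrics. Sub-Riemannian metrics in step 2 satisfy much stronger ones [LNNR]. For word balls, the best general volume estimate is $cn^Q+O(n^{Q-1})$ in step 2, due to Stoll [St], and $cn^Q+O(n^{Q-1/s})$ for $s\ge3$, due to Gianella [Gi] (see [Bo]). Here $Q=\sum_j j\dim V_j$.

### New results

A *chain* is a sequence of integers $\mathbf w=(w_0,\dots,w_m)$ with $m\ge0$, $w_0\ge2$ and $w_i>2w_{i-1}$. Put
$$\lambda(\mathbf w)=\frac{w_0}{w_0-1}+\sum_{i=1}^m\frac{w_i-2w_{i-1}}{w_i-1}.$$
For $2\le k\le b$, let $\Lambda(k,b)$ be the maximum of $\lambda$ over chains with $w_0=k$ and $w_m\le b$. Let $\Lambda_s=\Lambda(2,s)$. Define $\Lambda_s^{\rm odd}$ in the same way, requiring $w_1,\dots,w_m$ to be odd. By Lemma 1 below, both equal
$$\frac{\ln s}{c_*}+O(1),\qquad c_*=\min_{r>2}\frac{\ln r}{1-2/r}=2.678\ldots\tag{3}$$

**Theorem A.**

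(a) Let $2\le k\le b$, and let $\mathfrak n\subset\mathfrak g^k$ be an ideal of $\mathfrak g$ with $\mathfrak n\cap\mathfrak g^{b+1}=0$. If two geodesic metrics satisfy $B_1+\mathfrak n=B_2+\mathfrak n$, then
$$|d_1-d_2|\le C(1+d_1)^{1-1/\Lambda(k,b)}.$$
In particular, (1) holds with $1/\Lambda_s$ in place of $1/s$.

(b) If $\pi(B)=\operatorname{conv}\pi(S)$, then $|d_S-d|\le C(1+d)^{1-1/\Lambda_s}$ on $\Gamma$.

Let $\kappa$ be the maximum of $a/j$ over all defects, with $\kappa=0$ if there are none. Exponents of this form were introduced by Cornulier [Co] for sublinear bilipschitz equivalence.

**Theorem B (quantitative Pansu theorem).** Let $d$ be a geodesic metric and let $\mathfrak n$ be the ideal generated by $(\mathrm{id}-\pi)\Delta$. If $\mathfrak n\ne0$, let $k$ and $b$ be the largest integers with $\mathfrak n\subset\mathfrak g^k$ and $\mathfrak n\cap\mathfrak g^b\ne0$. Put
$$\theta=\min\{1-\kappa,\ 1/\Lambda(k,b)\},$$
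omitting the second term if $\mathfrak n=0$. Then, for $R\ge1$ and $d_\infty(0,p),d_\infty(0,q)\le R$,
$$|d(p,q)-d_\infty(p,q)|\le CR^{1-\theta},\qquad D_d(R)\le CR^{1-\theta}.$$
Outside the trivial case $\kappa=0$, $\mathfrak n=0$ (where $d=d_\infty$), we have $\theta\ge\alpha_\infty/\beta$. This inequality is strict if $\kappa=0$ and $b>k$.

**Corollary.** Word balls have cardinality $cn^Q+O(n^{Q-\min\{1-\kappa,\,1/\Lambda_s\}})$.

This improves Gianella's bound whenever $s\ge3$ and $\kappa<1-1/s$. For free nilpotent groups and unitriangular groups, $\kappa=0$.

The next two theorems show that both terms in $\theta$ are needed. Their Gromov–Hausdorff bounds do not depend on any identification of $G$ with $G_\infty$.

**Theorem C.** For every $s\ge2$ there are a stratified group of step $s$, a geodesic metric $d$, and $T\in V_1$ with $d_\infty(0,RT)=R$, such that for large $R$
$$d(0,RT)-R\ge cR^{1-1/\Lambda_s^{\rm odd}},\qquad D_d(R)\ge cR^{1-1/\Lambda_s^{\rm odd}}.$$
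The first inequality also holds for a word metric, along an arithmetic progression of $R$. It holds for a sub-Riemannian metric with $\Lambda^{\rm odd}_s-1$ in place of $\Lambda^{\rm odd}_s$.

Thus the best exponent in (1), and in Pansu's theorem for stratified groups, lies between $1/\Lambda_s$ and $1/\Lambda_s^{\rm odd}$. These numbers coincide for $s\le4$ and for odd $s\le21$.

| step $s$ | 3 | 4 | 5 | 7 | 9 | 21 | $s\to\infty$ |
|---|---|---|---|---|---|---|---|
| previous exponent | 1/3 | 1/4 | 1/5 | 1/7 | 1/9 | 1/21 | $1/s$ |
| optimal exponent | 1/2 | 1/2 | 4/9 | 2/5 | 8/21 | 20/57 | $\sim c_*/\ln s$ |

Conjecture (I) therefore holds exactly for $s\le4$. No positive exponent works in all steps, even for sub-Riemannian metrics.

**Theorem D.** For all $2\le i<j$ there is a group of step $j$ with $\kappa=i/j$ and a geodesic metric with $\Delta=V_1$ and $D_d(R)\asymp R^{i/j}$. For every $s\ge3$ there is a word metric in step $s$ with $D_{d_S}(R)\asymp R^{1-1/s}$.

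So Conjecture (II) fails in every step $s\ge3$. We do not determine the exact optimal exponent in (1) when $\Lambda_s^{\rm odd}<\Lambda_s$. The first such case is $s=6$.

## 2. Preliminaries

Implicit constants depend only on the fixed groups, gradings, metrics and compact sets.

**Lemma 1.**

1. For $k\le v<w$, we have $\Lambda(k,w)\ge\Lambda(k,v)+\frac{w-2v}{w-1}$.
2. $\Lambda(k,b)\le\Lambda_b$. Also $\Lambda(k,b)\le b/(k-1)$, strictly if $b>k$.
3. Both $\Lambda_s$ and $\Lambda_s^{\rm odd}$ satisfy (3).
4. $\Lambda_s=2$ for $s\le4$, and $\Lambda_s=\lambda(2,s)=3-\frac3{s-1}$ for $5\le s\le21$.

*Proof.* (1) If $w\le2v$, use monotonicity. Otherwise append $w$ to an optimal chain for $\Lambda(k,v)$.

(2) Replacing $w_0$ by $2$ does not decrease $\lambda$. The $i$-th summand is less than $(w_i-w_{i-1})/(k-1)$, which gives the second claim.

(3) Put $r_i=w_i/w_{i-1}$. Since $\sum1/w_i\le1$, we have $\lambda=\sum(1-2/r_i)+O(1)\le(\ln s)/c_*+O(1)$. Conversely, let $r_*$ attain the minimum in (3), and let $w_i$ be the least odd integer at least $r_*w_{i-1}$. This chain can be continued for $\ln s/\ln r_*+O(1)$ steps, and each step contributes at least $1-2/r_*$.

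(4) For $s\le4$ we have $m=0$. For $s\le21$ we have $m\le2$, and for integers $v$ and $w\le 21$,
$$\lambda(2,v,w)-\lambda(2,w)=\frac{v-4}{v-1}-\frac{2v-4}{w-1}\le-\frac{(v-6)(v-7)}{10(v-1)}\le0.\qquad\square$$

Fix a norm $\|\cdot\|$ on $\mathfrak g$ and put $\langle x\rangle=\max_j\|\pi_jx\|^{1/j}$. Let $|x|$ be the word length for a compact symmetric neighbourhood of $0$. We use the standard estimates [Gu, LD]
$$1+|x|\asymp1+\langle x\rangle\asymp1+d(0,x),\qquad d_\infty(0,x)\asymp\langle x\rangle.\tag{4}$$
Also $d(0,x)\lesssim|x|$ on $G$, and $d_S(0,x)\lesssim|x|$ on $\Gamma$.

By Malcev's theory [Ra, Chapter II], $\Gamma\cap\mathfrak g^j$ is cocompact in $\mathfrak g^j$, and $\pi_j(\Gamma\cap\mathfrak g^j)$ is a lattice in $V_j$. If $\mathfrak g$ has a rational structure, finitely many rational Lie generators generate a lattice of $G$. That lattice contains a positive integer multiple of every rational vector.

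For $L\ge1$ put $\|x\|_L=\sum_jL^{-j}\|\pi_jx\|$. Since $[V_i,V_j]\subset\mathfrak g^{i+j}$, we have $\|[x,y]\|_L\lesssim\|x\|_L\|y\|_L$ uniformly in $L$. With (4), this gives
$$|g|\lesssim L\quad\Longrightarrow\quad\|\mathrm{Ad}_gx\|_L\lesssim\|x\|_L.\tag{5}$$
If $\sum\|x_i\|_L$ is less than a small constant, the Baker–Campbell–Hausdorff formula and induction give, uniformly in $n$ and $L$,
$$\Big\|x_1\cdots x_n-\sum x_i\Big\|_L\lesssim\Big(\sum\|x_i\|_L\Big)^2.\tag{6}$$

## 3. Correcting errors along a path

The proofs of (1) and (2) correct the accumulated error at the end of a path. We correct it at selected points along the path instead, treating each layer at its own scale. Carathéodory's theorem selects the points so that the error cancels exactly to first order.

**Proposition 2.** Consider either of the following cases.

- *Continuous case:* $H$ is the subgroup $\mathfrak n$, with $k,b$ as in Theorem A(a), and $a_i\in G$.
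- *Lattice case:* $H=\Gamma\cap\mathfrak g^2$, $k=2$, $b=s$, and $a_i\in\Gamma$.

Suppose that $a_1,\dots,a_n$ and $c_1,\dots,c_n$ lie in a fixed compact set, with all $c_i\in H$. Then there are $h_i\in H$ with
$$a_1c_1\cdots a_nc_n=a_1h_1\cdots a_nh_n,\qquad\sum|h_i|\lesssim n^{1-1/\Lambda(k,b)}.$$

*Proof.* We may assume that $n$ is large. We may also assume that it is a power of $2$: append trivial factors, and absorb the extra $h_i$ into $h_n$ at the end.

**Lifts.** Put $H^w=H\cap\mathfrak g^w$ and $\mathcal L_w=\pi_w(H^w)$. To each $v\in\mathcal L_w$ we assign $\hat v\in H^w$ with $\pi_w\hat v=v$ and $\hat0=0$.

In the continuous case, the statement does not involve the grading. Choose the grading so that $\mathfrak n=\bigoplus_j(\mathfrak n\cap V_j)$, and take $\hat v=v$. In the lattice case, cocompactness of $H^{w+1}$ lets us take $\hat v=v\cdot r(v)$, with $r(v)\in\mathfrak g^{w+1}$ bounded.

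**Scales.** Put $\ell=n^{-1/\Lambda(k,b)}$. Choose powers of two $L_k\le\dots\le L_b=n$ with $L_w\asymp\ell^{-\Lambda(k,w)}$, and put $L_{b+1}=n$. Note that $\ell L_w\gtrsim1$. Divide $\{1,\dots,n\}$ into consecutive *$w$-blocks* of length $L_w$.

For $w=k,\dots,b+1$ we write the given product as $\prod a_ih_ic_i$, with new elements $h_i\in H$ and $c_i\in H^w$. We require that on every $w$-block $I$, and for every $j$,
$$\frac1{L_w}\sum_I|h_i|\lesssim\ell,\qquad
\frac1{L_w}\sum_I\|\pi_jc_i\|\lesssim1+\sum_{k\le v<w}\ell^{2v}L_v^{j-1}.\tag{7}$$
For $w=k$, take $h_i=0$. Since $H^{b+1}$ is trivial, the case $w=b+1$ proves the proposition.

Assume (7) for some $w\le b$. Fix a $w$-block $I$ and write $L=L_w$. For $j\ge w$ we have $L^{1-j}\lesssim\ell^w$, because $\Lambda(k,w)\ge k/(k-1)\geq w/(w-1)$. For $j\geq w>v$, Lemma 1(1) gives
$$\ell^{2v}(L_v/L)^{j-1}\le\ell^{2v}(L_v/L)^{w-1}\lesssim\ell^w.$$
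Hence
$$\sum_I\|c_i\|_L\lesssim\ell^w.\tag{8}$$
In the lattice case we also have $L^{-w}\lesssim\ell^{2w}$, because $\Lambda(2,w)\ge2$.

**Splitting off layer $w$.** Put $v_i=\pi_wc_i$ and $c_i'=\hat v_i^{-1}c_i\in H^{w+1}$. In the lattice case, $\sum_I\|\hat v_i-v_i\|_L\lesssim L\cdot L^{-w-1}\lesssim\ell^{2w}$. So in both cases (6) and (8) give
$$\sum_I\|c_i'-(c_i-v_i)\|_L\lesssim\ell^{2w}.\tag{9}$$

**Concentrating layer $w$.** Put $g_i=a_ih_i$. Let $A_i$ be the adjoint action of $\big(\prod_{i'\in I,\,i'>i}g_{i'}\big)^{-1}$. For any elements $x_i$,
$$\prod_Ig_ix_i=\Big(\prod_Ig_i\Big)\prod_IA_ix_i.$$
By (5) and (7), the $A_i$ are uniformly bounded for $\|\cdot\|_L$. They preserve $H^w$, and $\pi_wA_i=\pi_w$ on $\mathfrak g^w$.

Apply Carathéodory's theorem for convex cones to the vectors $(A_iv_i,\|v_i\|)\in\mathfrak g\times\mathbb R$. It gives $t_i\ge0$, at most $\dim G+1$ of them nonzero, such that
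$$\sum_It_iA_iv_i=\sum_IA_iv_i,\qquad\sum_It_i\|v_i\|=\sum_I\|v_i\|\lesssim(\ell L)^w.\tag{10}$$
Applying $\pi_w$ gives $\sum t_iv_i=\sum v_i\in\mathcal L_w$.

In the continuous case put $z_i=t_iv_i$. In the lattice case, round the nonzero $t_iv_i$ to points $z_i\in\mathcal L_w$ at bounded distance, adjusting one of them so that $\sum z_i=\sum v_i$. Put $z_i=0$ at the other indices. In both cases,
$$\sum_I\|\hat z_i-t_iv_i\|_L\lesssim\ell^{2w},\qquad\sum_I|\hat z_i|\lesssim\ell L.\tag{11}$$
The second bound uses (4), (10), and the bounded number of nonzero terms.

**The remainder.** Define $\xi$ by $\prod_Ig_ic_i=\big(\prod_Ig_i\hat z_ic_i'\big)\xi$. Then
$$\xi=\Big(\prod_I(A_i\hat z_i)(A_ic_i')\Big)^{-1}\prod_IA_ic_i\in H^w.$$
Since $\pi_w\xi=\sum v_i-\sum z_i=0$, we have $\xi\in H^{w+1}$. By (6) and (8)–(11),
$$\|\xi\|_L\lesssim\Big\|\sum_IA_i(v_i-t_iv_i)\Big\|_L+\ell^{2w}=\ell^{2w}.$$

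Replace $h_i$ by $h_i\hat z_i$. Replace $c_i$ by $c_i'$, except at the last index of $I$, where we use $c_i'\xi$. The product is unchanged. The average of $|h_i|$ over $I$ increases by $O(\ell)$. For $j>w$, the average of $\|\pi_jc_i\|$ increases by $O(\ell^{2w}L^{j-1})$.

Do this on every $w$-block. Each $(w+1)$-block is a union of $w$-blocks, so (7) holds for $w+1$. $\square$

## 4. The upper bounds

**Proof of Theorem A(a).** By measurable selection, a control with values in $B_1$ is congruent modulo $\mathfrak n$ to one with values in $B_2$, and conversely. So the closed unit balls of $d_1$ and $d_2$ have the same image in $G/\mathfrak n$.

If $d_1(0,g)\le n$, we can therefore write $g=\prod_{i=1}^na_ic_i$, with $d_2(0,a_i)\le1$ and $c_i\in\mathfrak n$ bounded. Proposition 2 gives $d_2(0,g)\le n+O(n^{1-1/\Lambda(k,b)})$. Exchange the metrics to finish. $\square$

**Proof of Theorem A(b).** Each element of $S$ has the form $ac$ with $a\in B$ and $c\in\mathfrak g^2$. The continuous case of Proposition 2 gives $d\le d_S+O(d_S^{1-1/\Lambda_s})$.

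Conversely, let $g\in\Gamma$ with $d(0,g)\le n$. Choose $0=x_0,\dots,x_n=g$ with $d(x_{i-1},x_i)\le1$. Write $\pi x_i-\pi x_{i-1}=\sum_{a\in S}t_{i,a}\pi(a)$ as a convex combination.

Choose $a_i\in S$ successively, so as to maximize $\sum_{m\le i}t_{m,a}-\#\{m<i:a_m=a\}$. These numbers sum to $1$, so the maximum is positive. Hence the discrepancies $\sum_{m\le i}t_{m,a}-\#\{m\le i:a_m=a\}$ stay at least $-1$. They sum to zero, so they are bounded. Thus $\pi(a_1\cdots a_i)-\pi x_i$ is bounded.

Choose $y_i\in\Gamma$ at bounded distance from $x_i$, with $y_0=0$ and $\pi y_i=\pi(a_1\cdots a_i)$. To do so, take any lattice point near $x_i$ and correct it by one of finitely many elements of $\Gamma$. This is possible because $\pi(\Gamma)$ is discrete.

Then $y_{i-1}^{-1}y_i=a_ic_i$ with $c_i\in\Gamma\cap\mathfrak g^2$ bounded. The lattice case of Proposition 2 gives $d_S(0,y_n)\le n+O(n^{1-1/\Lambda_s})$. Finally, $d_S(y_n,g)$ is bounded. $\square$

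**Proof of Theorem B.** Let $d'$ be the geodesic metric on $G$ with unit ball $\pi(B)\subset V_1$. If $\mathfrak n=0$ then $d=d'$. Otherwise Theorem A(a) gives $|d(p,q)-d'(p,q)|\lesssim R^{1-1/\Lambda(k,b)}$. We now show that $|d'(p,q)-d_\infty(p,q)|\lesssim R^\kappa$.

We use an estimate in the spirit of [Co]. Let $P$ be a fixed Lie polynomial, and let $P_\infty$ denote its evaluation in $\mathfrak g_\infty$. If every argument $x$ satisfies $\langle x\rangle\lesssim R$, then
$$\langle P-P_\infty\rangle\lesssim R^\kappa.\tag{12}$$
To see this, expand $P$ into iterated brackets of homogeneous components. A bracket of total weight $a$ has norm $O(R^a)$, and its $V_a$-component is the corresponding bracket in $\mathfrak g_\infty$. Any other nonzero component lies in some $V_j$ with $a\le\kappa j$.

Take the $V_1$-valued control of a geodesic from $p$ to $q$, for either $d'$ or $d_\infty$. Its length is $O(R)$. Its endpoint in the free step-$s$ nilpotent group over $V_1$ is a product of a fixed number $M$ of elements $x_i\in V_1$ with $\|x_i\|\lesssim R$ [FS, Lemma 1.40]. Both $G$ and $G_\infty$ are quotients of this free group. So in both groups the control leads from $p$ to the product $px_1\cdots x_M$.

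Let $P$ be the Baker–Campbell–Hausdorff polynomial of $q^{-1}px_1\cdots x_M$, and apply (4) and (12). For a $d'$-geodesic, $P=0$, so
$$d_\infty(p,q)\le d'(p,q)+d_\infty(0,P_\infty)\le d'(p,q)+O(R^\kappa).$$
For a $d_\infty$-geodesic, $P_\infty=0$, and the reverse inequality follows in the same way.

This proves the first estimate. Since both metrics are geodesic, each $R$-ball lies within $O(R^{1-\theta})$ of the other. The bound on $D_d$ follows.

It remains to compare exponents. Let $\mathfrak i$ be an ideal as in the definition of $\beta$. The images of the $V_j$ in $\mathfrak g/\mathfrak i$ are in direct sum, so $\pi_j\mathfrak i\subset\mathfrak i$. Hence $(\mathrm{id}-\pi)\Delta\subset\mathfrak i$, which gives $\mathfrak n\subset\mathfrak i$ and $b\le\beta$. Also $\alpha_\infty\le k-1$. By Lemma 1(2),
$$1/\Lambda(k,b)\ge(k-1)/b\ge\alpha_\infty/\beta,$$
and the first inequality is strict if $b>k$.

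A bracket of total weight $a$ lies in $V_a+\mathfrak i$. So every defect has $j\le\beta$, and $1-a/j=(j-a)/j\ge\alpha_\infty/\beta$. $\square$

**Proof of the Corollary.** Put $\theta'=\min\{1-\kappa,1/\Lambda_s\}$, and let $\mathcal F$ be a bounded fundamental domain for $\Gamma$. By Theorems A(b) and B, the union of the sets $\gamma\mathcal F$ with $d_S(0,\gamma)\le n$ lies between the $d_\infty$-balls of radii $n\pm Cn^{1-\theta'}$. Lebesgue measure is a Haar measure for both group laws, and the volume of a $d_\infty$-ball of radius $r$ is proportional to $r^Q$. $\square$

## 5. The lower bound for stratified groups

The positivity of $\int y^2\,dx$ along forward-moving curves is a classical source of rigidity. Bodart [Bo] used the Engel group, where this phenomenon occurs, to disprove a different conjecture of [BL]. We use a tower of such integrals.

Fix a chain $(2,w_1,\dots,w_m)$ attaining $\lambda=\Lambda_s^{\rm odd}$. Put $a_i=(w_i-1)/2-w_{i-1}$, a nonnegative integer. Consider the following control system, with a constant $\mu>0$:
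$$\begin{gathered}
\dot t=u,\qquad\dot x=v_1,\qquad\dot q_0=\big(\mu(u+v_3)+xv_2,\ xu\big)\in\mathbb R^2,\\
\dot p_{i,j}=p_{i,j-1}u\quad(1\le j\le a_i),\qquad\dot q_i=|p_i|^2u\qquad(1\le i\le m).
\end{gathered}\tag{13}$$
Here $p_{i,0}$ means $q_{i-1}$, and $p_i$ means $p_{i,a_i}$. The $p_{1,j}$ lie in $\mathbb R^2$, and in this section $|\cdot|$ is the Euclidean norm. Time is denoted by $\tau$. We fix $\nu\in\{\frac12,1\}$ and assume that
$$|u|\le1,\qquad|v_1|,|v_2|,|v_3|\le2e^\nu,\qquad\text{where }e=1-u.\tag{14}$$

**Proposition 3.** Let $\mu=1$ and let $R$ be large. Suppose that a solution on $[0,R+E]$ starts at the origin and ends with $t=R$ and all other coordinates zero. Then $E\gtrsim R^{1-1/(\lambda-2+2\nu)}$.

Give weight $1$ to $\tau,t,x,\mu$, weight $w_i$ to $q_i$, and weight $w_{i-1}+j$ to $p_{i,j}$. The system is invariant under the corresponding dilations.

For $i\ge1$, the variables $\mu$, $x$ and $p_{i',j}$, with $1\le i'\le i$ and $0\le j\le a_{i'}$, form a closed subsystem. Summing over their scalar components $y$, of weights $\omega(y)$, put
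$$N_i=c\Big(\sum_y|y|^{2\cdot s!/\omega(y)}\Big)^{1/(2\cdot s!)}.$$
Since $|\dot y|\lesssim N_i^{\omega(y)-1}$, we can fix $c>0$ so that every $N_i$ is $\frac1{10}$-Lipschitz in $\tau$. We have $N_{i-1}\le N_i$ and $|p_i|^2\lesssim N_i^{w_i-1}$.

**Lemma 4.** There is $\delta>0$ with the following property. Let $J$ be a time interval with endpoint $\tau_0$ and length $N=N_i(\tau_0)$. Let $J'$ be the half of $J$ farther from $\tau_0$. If $\int_Je\le\delta N$, then $\int_{J'}|p_i|^2\ge\delta N^{w_i}$.

*Proof.* Translate and dilate so that $\tau_0=0$ and $N=1$. If no $\delta$ works, there is a sequence of solutions with $\int_Je\to0$ and $\int_{J'}|p_i|^2\to0$. By (14), $u\to1$ and $v_k\to0$ in $L^1(J)$.

The variables of the subsystem are uniformly bounded and Lipschitz. A subsequence therefore converges to a solution with $u=1$, $v_k=0$, $\mu\ge0$, $N_i(0)=1$, and $p_i=0$ on $J'$.

This solution is polynomial, so $p_i\equiv0$. Repeated differentiation shows that every $p_{i',j}$ in the subsystem vanishes, including $q_0$. Then $(\mu,x)=\dot q_0=0$, contradicting $N_i(0)=1$. $\square$

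*Proof of Proposition 3.* We have $\int e=E$. Moreover $E>0$, since otherwise the first component of $q_0$ would end at $R$. Put
$$L_m=R+E,\qquad\ell=E/L_m,\qquad L_{i-1}=L_i\,\ell^{(w_i-2w_{i-1})/(w_i-1)}.$$
Then $L_0=\ell^{\lambda-2}L_m$, so it suffices to prove
$$1\lesssim\ell^{2\nu}L_0.\tag{15}$$
We may assume that $\ell$ is smaller than any fixed positive constant.

If $m=0$, Jensen's inequality shows that $\int|v_k|$ and $\sup|x|$ are $O(\ell^\nu L_0)$. The first component of $q_0$ then gives $R\lesssim\ell^\nu L_0+\ell^{2\nu}L_0^2$, which implies (15).

Let $m\ge1$. For $i=m,\dots,1$ we find an interval $J_i$ of length $L_i$ such that
$$\int_{J_i}e\lesssim\ell L_i,\qquad\sup_{J_i}N_i\lesssim\ell L_i,\qquad\int_{J_i}|p_i|^2\lesssim(\ell L_i)^{w_i}.\tag{16}$$

**Step 1: the top level.** Take $J_m=[0,L_m]$ and $N_*=\max N_m$. By the Lipschitz bound, $N_*\le L_m/2$. Since $q_m$ returns to zero,
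$$\int|p_m|^2=\int|p_m|^2e\lesssim N_*^{w_m-1}E.$$
If $E\le\delta N_*$, Lemma 4 bounds the left side below by $\delta N_*^{w_m}$. So $N_*\lesssim E$ in every case, and (16) follows for $i=m$.

**Step 2: localization.** Assume (16) for some $i\ge1$. Write $w=w_i$, $w'=w_{i-1}$ and $L=L_{i-1}$.

By the weak $(1,1)$ maximal inequality, there is a point $\tau_0$ in the middle third of $J_i$ with the following property. Every interval $J\subset J_i$ containing $\tau_0$ satisfies
$$\frac1{|J|}\int_Je\lesssim\ell,\qquad\frac1{|J|}\int_J|p_i|^2\lesssim\ell^wL_i^{w-1}=\ell^{2w'}L^{w-1}.\tag{17}$$
Since $N_i(\tau_0)\lesssim\ell L_i$, Lemma 4 applies inside $J_i$. It gives $N_i(\tau_0)^{w-1}\lesssim\ell^{2w'}L^{w-1}$. For small $\ell$, the interval $I=[\tau_0-3L,\tau_0+3L]$ therefore lies in $J_i$, and $N_i\le L/2$ on $I$.

Fix a smooth even function $\psi$ that equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$, and is nonincreasing on $[0,\infty)$. Put
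$$\phi(\tau)=\frac{t(\tau)-t(\tau_0)}L,\qquad\Psi=\psi\circ\phi.$$
On $I$ we have $\dot\phi=u/L$ and $\phi(\tau)=(\tau-\tau_0)/L+O(\ell)$. Integrate by parts $a_i+1$ times using (13). There are no boundary terms, so
$$\Big|\int_I\Psi\dot q_{i-1}\Big|=L^{-a_i-1}\Big|\int_I\psi^{(a_i+1)}(\phi)\,p_iu\Big|\lesssim L^{-a_i}\ell^{w'}L^{(w-1)/2}=(\ell L)^{w'}.\tag{18}$$
The inequality uses Cauchy–Schwarz and (17).

**Step 3: descent, when $i\ge2$.** Let $M$ be the maximum of $\Psi N_{i-1}^{w'-1}$ on $I$. Let it be attained at $\tau_*$, and put $N_*=N_{i-1}(\tau_*)$. Since $\dot q_{i-1}=|p_{i-1}|^2(1-e)$, (17) and (18) give
$$\int_I\Psi|p_{i-1}|^2\le C(\ell L)^{w'}+CM\ell L.\tag{19}$$

We claim that $M\lesssim(\ell L)^{w'-1}$. Fix a large constant $K$. The claim is clear if $N_*\le K\ell L$, so suppose that $N_*>K\ell L$.

Let $J\subset I$ be the interval of length $N_*\le L/2$ that starts at $\tau_*$ and points towards $\tau_0$. By symmetry, suppose that $\tau_*\le\tau_0$. For large $K$, (17) gives $\int_Je\le\min\{\delta,\frac14\}N_*$.

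On the far half $J'$ we then have $\phi(\tau_*)\le\phi\le1$. Since $\psi$ is nondecreasing on $(-\infty,1]$, it follows that $\Psi\ge\Psi(\tau_*)$ on $J'$. By Lemma 4,
$$\int_I\Psi|p_{i-1}|^2\ge\delta MN_*\ge\delta KM\ell L.$$
Taking $K\ge2C/\delta$ in (19) proves the claim.

Now $\Psi=1$ on $J_{i-1}=[\tau_0-L/2,\tau_0+L/2]$. So the claim, (17) and (19) give (16) for $i-1$.

**Step 4: conclusion, when $i=1$.** Now $L=L_0$, and (18) reads $|\int_I\Psi\dot q_0|\lesssim\ell^2L^2$. We also have
$$\int_I\Psi u=L\int\psi\ge2L,\qquad\int_I|v_k|\lesssim\ell^\nu L.$$
The oscillation of $x$ on $I$ is thus $O(\ell^\nu L)$. The second component of $q_0$ gives $|\int_I\Psi xu|\lesssim\ell^2L^2$. Together these imply $\sup_I|x|\lesssim\ell^\nu L$.

The first component of $q_0$ now gives
$$2L\le\int_I\Psi u\lesssim\ell^2L^2+\ell^\nu L+\ell^{2\nu}L^2.$$
Absorbing the middle term proves (15). $\square$

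**Proof of the pointwise assertions of Theorem C.** Let $F$ be the free nilpotent group of step $s$ on $T,X,Y$, and put $Z=[X,Y]$. Let $G=F\times\mathbb RU$, with $V_1=\operatorname{span}(T,X,Y,U)$. Define $d$ by the $\ell^1$ norm for the five independent vectors
$$T+Z,\quad X,\quad Y,\quad U+Z,\quad U-Z.\tag{20}$$
Then $d_\infty$ is given by the $\ell^1$ norm for $T,X,Y,U$, and $d_\infty(0,RT)=R$.

Let $z$ be the first component of $q_0$. For $\mu=1$, the vector field of (13) is
$$u(\mathsf T+\mathsf Z)+v_1\mathsf X+v_2\mathsf Y+v_3\mathsf Z,\qquad\mathsf X=\partial_x,\quad\mathsf Y=x\partial_z,\quad\mathsf Z=\partial_z=[\mathsf X,\mathsf Y].$$
This defines $\mathsf T$. Each of $\mathsf T,\mathsf X,\mathsf Y$ lowers the weighted degree of polynomials by one. All coordinates have weight at most $s$, so brackets of length greater than $s$ vanish.

These vector fields and their brackets are triangular, hence complete. They therefore define a right action of $G$ in which $U$ acts trivially. The element $RT$ sends the origin to the point with $t=R$ and all other coordinates zero.

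Take a unit-speed $d$-geodesic from $0$ to $RT$, with controls $u,v_1,v_2,v_+,v_-$ in the basis (20). The corresponding orbit of the origin solves (13) with $v_3=v_+-v_-$. Condition (14) holds with $\nu=1$, so Proposition 3 gives the required bound.

If we instead declare (20) orthonormal, then still $d_\infty(0,RT)=R$, and (14) holds with $\nu=\frac12$. This gives the sub-Riemannian assertion.

Finally, let $S$ consist of the vectors (20) and their inverses. It generates a lattice containing $n_0T$ for some integer $n_0\ge1$. The metric $d_S$ has the same Pansu metric as the $\ell^1$ metric $d$, and $d_S\ge d$. $\square$

## 6. Gromov–Hausdorff lower bounds

Let $\delta_\epsilon$ act on $V_j$ by $\epsilon^j$, and put
$$x*_\epsilon y=\delta_\epsilon(\delta_\epsilon^{-1}x\cdot\delta_\epsilon^{-1}y),\qquad\rho_\epsilon(x,y)=\epsilon\,d(\delta_\epsilon^{-1}x,\delta_\epsilon^{-1}y).$$
The product $*_\epsilon$ is polynomial in $\epsilon$, and $*_0$ is the product of $G_\infty$. By Theorem B, $\rho_\epsilon\to\rho_0:=d_\infty$ locally uniformly.

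In this section, assume that $G_\infty=A\times A'$ is a product of stratified groups. Assume also that the norm defining $d_\infty$ is the $\ell^1$ norm $\|\cdot\|_1$ for a basis $(e_i)$ made of bases of their first layers. Then $d_\infty=d_A+d_{A'}$, where we regard the metrics of the factors as pseudometrics on $G_\infty$. Write $\pi=\pi_A+\pi_{A'}$.

We always have $\rho_\epsilon(x,y)\ge\|\pi(y-x)\|_1$. Call the pair $(x,y)$ *taut* if equality holds. The next lemma says that almost isometries preserve the abelianization with only a linear loss.

**Lemma 5.** Let $\epsilon_n\to0$ and $\eta_n\to0$, with $\eta_n>\epsilon_nD_d(1/\epsilon_n)$. After passing to a subsequence, there are a neighbourhood $\Omega$ of $0$ and maps $f_n:\Omega\to G_\infty$ such that, for all $x,y\in\Omega$:

1. $|d_\infty(f_nx,f_ny)-\rho_{\epsilon_n}(x,y)|\le2\eta_n$.
2. $\|\pi(f_ny-f_nx)-\pi(y-x)\|_1\le4\eta_n$.
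3. If $(x,y)$ is taut for $\rho_{\epsilon_n}$, then $d_A(f_nx,f_ny)\le\|\pi_A(y-x)\|_1+6\eta_n$, and likewise for $A'$.

*Proof.* **Open sets where the distance is linear.** For a sign vector $\sigma$, let $\chi_\sigma(g)=\sum\sigma_ig_i$, where $\pi g=\sum g_ie_i$. We claim that there is a nonempty open set $O_\sigma$ such that
$$\rho_\epsilon(0,g)=\chi_\sigma(g)\quad\text{for all }g\in O_\sigma\text{ and all small }\epsilon\ge0.\tag{21}$$

Choose $E_i\in B$ with $\pi E_i=\sigma_ie_i$. The vector $E_i^\epsilon=\epsilon^{-1}\delta_\epsilon E_i$ is polynomial in $\epsilon$, and $E_i^0=\sigma_ie_i$. These last vectors generate $\mathfrak g_\infty$. By Krener's theorem [Kr], there are indices $i_1,\dots,i_N$, with $N=\dim G$, for which the map
$$\Phi_\epsilon(t)=(t_1E^\epsilon_{i_1})*_\epsilon\dots*_\epsilon(t_NE^\epsilon_{i_N}),\qquad t\in(0,\infty)^N,$$
has invertible differential at some point when $\epsilon=0$. By the implicit function theorem, its image contains a fixed open set $O_\sigma$ for all small $\epsilon$. For $g=\Phi_\epsilon(t)$,
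$$\rho_\epsilon(0,g)\le\sum t_i=\chi_\sigma(g)\le\rho_\epsilon(0,g).$$
This proves (21). Every fixed dilate of $O_\sigma$ also satisfies (21), because $\rho_\epsilon(0,\delta_rg)=r\rho_{\epsilon/r}(0,g)$.

**Normalizing the maps.** By the hypothesis on $\eta_n$, there are maps $f_n$ from the unit ball of $\rho_{\epsilon_n}$ to that of $d_\infty$ satisfying (1). By the Arzelà–Ascoli argument, a subsequence converges uniformly on the $d_\infty$-ball of radius $\frac12$ to a distance-preserving map $f$.

By Pansu's differentiation theorem [P2], $f$ is Pansu differentiable at some interior point $x_0$. Its differential is a distance-preserving homomorphism, hence an isometric automorphism of $G_\infty$.

Precompose $f_n$ with left $*_{\epsilon_n}$-translation by $x_0$, and postcompose with a fixed isometry of $G_\infty$. We may then assume that $x_0=0$, $f(0)=0$, and $\delta_r^{-1}f\delta_r\to\mathrm{id}$ as $r\to0$. After replacing each $O_\sigma$ by a small fixed dilate, we can choose $g_\sigma\in O_\sigma$ in the domain of $f$ with $f(g_\sigma)\in O_\sigma$.

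**The estimates.** For $x$ in a small fixed neighbourhood $\Omega$ of $0$ and $n$ large, both $x^{-1}*_{\epsilon_n}g_\sigma$ and $(f_nx)^{-1}*_0f_ng_\sigma$ lie in $O_\sigma$. By (1) and (21),
$$|\chi_\sigma(f_ng_\sigma-f_nx)-\chi_\sigma(g_\sigma-x)|\le2\eta_n.$$
Subtract the same estimate for $y$ and maximize over $\sigma$. This gives (2).

By (2), $d_{A'}(f_nx,f_ny)\ge\|\pi_{A'}(y-x)\|_1-4\eta_n$. For a taut pair, (1) gives $d_\infty(f_nx,f_ny)\le\|\pi(y-x)\|_1+2\eta_n$. Subtracting gives (3). $\square$

**End of the proof of Theorem C.** Use the $\ell^1$ metric for (20), with $A=F$ and $A'=\mathbb RU$. Suppose that the bound on $D_d$ fails. Then Lemma 5 applies with $\eta_n=o(\epsilon_n^{1/\lambda})$.

Fix $r>0$ such that $r(T+U)$ and $rT$ lie in $\Omega$. The pairs $(0,r(T+U))$ and $(r(T+U),rT)$ are taut, because $\frac12(T+U)$ and $U$ belong to $B$. By Lemma 5(3) and 5(2),
$$d_A(f_n0,f_n(rT))\le r+12\eta_n,\qquad d_{A'}(f_n0,f_n(rT))\le4\eta_n.$$
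Hence $\rho_{\epsilon_n}(0,rT)\le r+18\eta_n$. But the pointwise bound gives $\rho_{\epsilon_n}(0,rT)\ge r+cr^{1-1/\lambda}\epsilon_n^{1/\lambda}$, a contradiction. $\square$

**Proof of Theorem D.** We use central products of filiform groups, whose sublinear bilipschitz geometry is studied in [Co, LPT]. Let $\mathfrak g$ have basis $X,Y_1,\dots,Y_{i-1},X',Y_1',\dots,Y_j'$, with nonzero brackets
$$[X,Y_a]=Y_{a+1}\ \ (a<i-1),\qquad[X,Y_{i-1}]=Y_j',\qquad[X',Y_a']=Y_{a+1}'\ \ (a<j).$$
Give $X,X'$ degree $1$, and give $Y_a,Y_a'$ degree $a$. This is an asymptotic grading whose only defect is $(i,j)$. Let $d$ be given by the $\ell^1$ norm for $X,Y_1,X',Y_1'$. Theorem B gives $D_d(R)\lesssim R^{i/j}$.

In the Lie algebra of $*_\epsilon$, the only change is $[X,Y_{i-1}]=\epsilon^{j-i}Y_j'$. Thus $G_\infty=A\times A'$, where $A$ is spanned by the unprimed vectors and $A'$ by the primed ones.

Suppose that the lower bound fails. Then Lemma 5 applies with $\eta_n=o(\epsilon_n^{1-i/j})$. Fix a small $r>0$ and put
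$$\zeta_n=r^i\epsilon_n^{j-i}Y_j',\qquad r_n=r^{i/j}\epsilon_n^{1-i/j}.$$

For $*_{\epsilon_n}$, the element $\zeta_n$ is the iterated group commutator of the $i$ elements $rX,\dots,rX,rY_1$. So $0$ is joined to $\zeta_n$ by a bounded number of taut steps with zero $\pi_{A'}$-increment. For small $r$, these steps stay in $\Omega$. Lemma 5(3) gives $d_{A'}(f_n0,f_n\zeta_n)\lesssim\eta_n$.

The same element is the iterated commutator of the $j$ elements $r_nX',\dots,r_nX',r_nY_1'$. In the same way, $d_A(f_n0,f_n\zeta_n)\lesssim\eta_n$. Hence $\rho_{\epsilon_n}(0,\zeta_n)\lesssim\eta_n$. But (4) gives, for large $n$,
$$\rho_{\epsilon_n}(0,\zeta_n)=\epsilon_n\,d\big(0,(r/\epsilon_n)^iY_j'\big)\gtrsim r_n.$$
This is a contradiction, so $D_d(R)\asymp R^{i/j}$.

Finally, take $(i,j)=(s-1,s)$ and $S=\{\pm X,\pm Y_1,\pm X',\pm Y_1'\}$. This set generates a lattice. By Theorem A(b) and cocompactness, the $R$-balls of $d_S$ and $d$ are at Gromov–Hausdorff distance $O(R^{1-1/\Lambda_s})$. Since $\Lambda_s<s$ for $s\ge3$, it follows that $D_{d_S}(R)\asymp R^{1-1/s}$. $\square$
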